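\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}

\title{A sharp Riesz--Sobolev inequality in the rotation group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $a\leq\frac12$ we determine the largest probability that $g$, $h$ and $gh$ all belong to a subset of $\SO_3(\mathbb{R})$ of Haar measure $a$. It is attained by the set of rotations that move a given point of the sphere by at most a given angle. More generally, we prove the sharp Riesz--Sobolev inequality for three subsets of $\SO_3(\mathbb{R})$ whenever the spherical triangle formed by their radii has no obtuse angle. No smallness or symmetry is assumed, and the same bounds hold in every compact connected semi-simple Lie group.

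We also show that $\mu(A^2)\geq\frac{17}{5}\mu(A)(1-\mu(A))$ for sets of any measure. The strong Breuillard--Green conjecture, which predicts the constant $4$, remains open. The proofs combine a second variation along translations with an explicit barrier.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a compact connected group and let $\mu$ be its Haar probability measure. Given measurable subsets $A,B,C\subset G$, consider
\[T(A,B,C):=(\mu\otimes\mu)\{(g,h)\in A\times B \mid gh\in C\}.\]
How large can $T(A,B,C)$ be when the three measures are prescribed? The Euclidean version of this question is answered by the Riesz--Sobolev inequality \cite{Riesz,Sobolev}: balls centred at the origin are optimal. In the circle, arcs are optimal \cite{FL}. The value given by arcs is an upper bound in every compact connected group \cite{Satomi}, so the question is answered for the groups that map onto the circle. Semi-simple groups have no such quotient. To our knowledge, the maximum had not been determined in any of them, apart from the degenerate cases in which a trivial bound is attained.

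The first case is $G=\SO_3(\mathbb{R})$, where there is a natural candidate. Fix a unit vector $\mathbf n\in\mathbb{R}^3$ and, for $a\in[0,1]$, define the \emph{tube}
\[D_a:=\{g\in\SO_3(\mathbb{R}) \mid \langle g\mathbf n,\mathbf n\rangle\geq1-2a\}.\]
It has measure $a$, and we call $\arccos(1-2a)$ its \emph{radius}. Radii add when tubes are multiplied, until they reach $\pi$. This led Jing, Tran and Zhang to the following conjecture.

\begin{conjecture}[Strong Breuillard--Green conjecture, \cite{JTZ}]\label{conj:BG}
If $A\subset\SO_3(\mathbb{R})$ is open and $\mu(A)\leq\frac12$, then $\mu(A^2)\geq4\mu(A)(1-\mu(A))$.
\end{conjecture}

The corresponding prediction for $T$ is that tubes are optimal. Write
\[S(a,b,c):=T(D_a,D_b,D_c).\]

\begin{conjecture}[Riesz--Sobolev inequality in $\SO_3(\mathbb{R})$]\label{conj:RS}
For all measurable $A,B,C\subset\SO_3(\mathbb{R})$ we have $T(A,B,C)\leq S(\mu(A),\mu(B),\mu(C))$.
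\end{conjecture}

We have not seen this formulation in print. It contains Conjecture \ref{conj:BG}, as one sees by taking $B=A$ and $C=A^2$.

Our main result solves the extremal problem for a single set of any measure up to $\frac12$.

\begin{theorem}[The largest number of solutions]\label{thm:diagonal}
Let $G$ be a compact connected semi-simple Lie group of positive dimension, and let $A\subset G$ be measurable with $a:=\mu(A)\leq\frac12$. Put $x:=1-2a$. Then
\[T(A,A,A)\leq\frac1{4\pi}\left(3x(1+x)\arccos\frac{x}{1+x}+\pi(1-3x)-(1-x)\sqrt{1+2x}\right).\]
Equality holds for $G=\SO_3(\mathbb{R})$ and $A=D_a$.
\end{theorem}

The right-hand side is asymptotic to $(1-\frac{3\sqrt3}{4\pi})a^2\approx0.587a^2$ as $a\to0$, and it equals $\frac{\pi-1}{4\pi}$ at $a=\frac12$. The bound coming from arcs is $\frac34a^2$. We have
\[T(A,A,A)+T(A^c,A^c,A^c)=1-3a+3a^2,\]
so the theorem also gives the \emph{least} number of solutions in a subset of $\SO_3(\mathbb{R})$ of any measure at least $\frac12$.

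Theorem \ref{thm:diagonal} is the diagonal case of an inequality for three sets.

\begin{theorem}[Riesz--Sobolev for non-obtuse triangles]\label{thm:RS}
Let $G$ be a compact connected semi-simple Lie group of positive dimension. Let $A,B,C\subset G$ be measurable sets whose measures $a,b,c$ satisfy
\begin{equation}\label{eq:acute}
a\leq b+c-2bc,\qquad b\leq c+a-2ca,\qquad c\leq a+b-2ab.
\end{equation}
Then $T(A,B,C)\leq S(a,b,c)$.
\end{theorem}

Condition \eqref{eq:acute} says that the spherical triangle whose sides are the radii of $D_a,D_b,D_c$ has no obtuse angle. The proof also covers triangles with a right angle or with exactly two obtuse angles. The inequality is sharp whenever $G$ maps onto $\SO_3(\mathbb{R})$, since tubes can then be pulled back to $G$.

We do not prove Conjecture \ref{conj:RS} for the remaining triangles, and these are the ones on which Conjecture \ref{conj:BG} depends. For them our argument gives a weaker estimate, with the following consequence.

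\begin{theorem}[Product sets of arbitrary measure]\label{thm:product}
Let $G$ be a compact connected semi-simple Lie group of positive dimension, and let $A,B\subset G$ be compact sets of measures $a,b\in(0,1)$. Then
\[\mu(AB)>a(1-b)+b(1-a)+\tfrac75\sqrt{a(1-a)b(1-b)}.\]
In particular, $\mu(A^2)>\frac{17}5\mu(A)(1-\mu(A))$.
\end{theorem}

Tubes with $a+b\leq1$ give equality when $\frac75$ is replaced by $2$. By inner regularity, the non-strict inequality holds for measurable sets if $AB$ is given its inner measure.

\subsection{Historical background}
Kemperman \cite{Kemperman} proved that $\mu(AB)\geq\min(\mu(A)+\mu(B),1)$ for non-empty compact subsets of a compact connected group. Versions of this inequality that count representations were studied by Tao \cite{Tao} and by Christ and Iliopoulou \cite{CI} in abelian groups, and by Satomi \cite{Satomi} in unimodular groups. In all of them the extremal sets are one-dimensional.

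For semi-simple groups, Jing and Tran \cite{JT} improved Kemperman's bound for $\mu(A^2)$ by a term $\eta\mu(A)|1-2\mu(A)|$, where $\eta>0$ is a very small constant. Jing, Tran and Zhang \cite{JTZ} then answered a question of Breuillard and Green by showing that $\mu(A^2)>(4-\epsilon)\mu(A)$ once $\mu(A)$ is small enough in terms of $\epsilon$. Theorem \ref{thm:product} is weaker than their result for very small sets. Its interest is that it is explicit and applies at every measure.

Exact rearrangement inequalities are usually proved by symmetrisation, as in Burchard's analysis of the Euclidean inequality \cite{Burchard}. On spheres, Baernstein and Taylor \cite{BT} rearranged two functions against a radial decreasing kernel. Their theorem gives Conjecture \ref{conj:RS} when one of the three sets is already a tube. No symmetrisation is known that applies to three arbitrary subsets of $\SO_3(\mathbb{R})$, and we do not use one.

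\subsection{A look at the methods}
Let $M(a,b,c)$ be the largest value of $T$ for the measures $a,b,c$. We prove a differential inequality for $M$ and compare $M$ with $S$ by the maximum principle.

The quantity $T$ is unchanged when $(A,B)$ is replaced by $(Ag,g^{-1}B)$. Differentiating this symmetry at a maximiser gives two vector-valued functions $V$ and $W$, which play the role of normal vectors to $A$ and $B$. We test the second variation on their lengths. The resulting inequality involves only the distribution of the angle between $V$ and $W$.

There are then two cases. If $V$ spans a plane, the maximiser has a circle of symmetries and the angle is uniformly distributed. This gives precisely the equation satisfied by $S$. Otherwise $V$ spans at least three dimensions, because a compact semi-simple Lie algebra has no subalgebra of codimension one. For a suitable scalar product, the cosine of the angle then has second moment at most $\frac13$. This gives a stronger inequality than the first case when the relevant angle of the spherical triangle is between about $58^\circ$ and $122^\circ$, and a weaker one otherwise. The main work is to stop the loss at very obtuse triangles from propagating to the non-obtuse ones. We do so with an explicit barrier, whose verification reduces to inequalities in one variable.

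Several ingredients have well-known precedents. Bavard and Pansu \cite{BP} derived differential inequalities for isoperimetric profiles from the second variation. Infinitesimal translations are used in the second variation of a non-local functional by Heilman and Tarter \cite{HT}. Our choice of scalar product is Petty's position of minimal surface area \cite{Petty}. That high multiplicity forces an eigenvalue to be small is the principle of Sarnak and Xue \cite{SX} and Gowers \cite{Gowers}. The comparison argument is the usual one for viscosity solutions \cite{CIL}. We prove everything that we need from these methods.

\subsection{Outline of the paper}
In \S\ref{sec:model} we compute the second derivatives of $S$ and record the symmetries of the problem. The differential inequality for $M$ is established in \S\ref{sec:variation}, and the barrier is constructed in \S\ref{sec:barrier}. We prove the three theorems in \S\ref{sec:proofs} and discuss what remains open in \S\ref{sec:closing}. The numerical estimates are collected in Appendix \ref{sec:appendix}.

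\subsection{Notation}
From now on $G$ is a compact connected semi-simple Lie group of positive dimension. Its Lie algebra $\mathfrak g$ carries an $\Ad(G)$-invariant scalar product $\langle\cdot,\cdot\rangle$, and integrals over $G$ are taken with respect to $\mu$. We extend $T$ to functions by
\[T(f_1,f_2,f_3):=\iint f_1(g)f_2(h)f_3(gh)\,dg\,dh.\]
Let $M(a,b,c)$ be the supremum of $T$ over measurable $f_1,f_2,f_3:G\to[0,1]$ with integrals $a,b,c$. Given a closed connected subgroup $H$, define $M_H$ in the same way, with $f_1$ right $H$-invariant and $f_2$ left $H$-invariant.

To a point $(a,b,c)\in[0,1]^3$ we attach
\[(x,y,z):=(1-2a,1-2b,1-2c)=(\cos\theta_1,\cos\theta_2,\cos\theta_3),\qquad\theta_i\in[0,\pi],\]
and $(p,q,r):=(\sin\theta_1,\sin\theta_2,\sin\theta_3)$. Let $\cE\subset(0,1)^3$ be the open set on which
\[1-x^2-y^2-z^2+2xyz=p^2q^2-(xy-z)^2\]
is positive, and write $\Delta$ for the square root of this quantity on $\cE$. The points of $\cE$ are those for which $\theta_1,\theta_2,\theta_3$ are the sides of a non-degenerate spherical triangle. We write $\gamma_i$ for the angle opposite to $\theta_i$ and put $\xi_i:=-\cos\gamma_i$. Thus
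\begin{equation}\label{eq:xi}
\xi_1=\frac{yz-x}{qr},\qquad\xi_2=\frac{zx-y}{rp},\qquad\xi_3=\frac{xy-z}{pq},\qquad\Delta=pq\sqrt{1-\xi_3^2}.
\end{equation}
Subscripts $a,b,c,x,y$ on a function denote partial derivatives.

\section{Tubes and spherical triangles}\label{sec:model}

\subsection{Symmetries and trivial bounds}
Let $\Gamma$ be the group of transformations of the cube generated by the permutations of $(x,y,z)$ and by $(x,y,z)\mapsto(-x,-y,z)$. Put
\[m(a,b,c):=\min\{ab,\ bc,\ ca,\ 1-a-b-c+ab+bc+ca\}.\]
If $v_1,v_2,v_3$ are independent uniform points of the sphere, then
\begin{equation}\label{eq:threepoints}
S(a,b,c)=\mathbb{P}\bigl(\langle v_1,v_2\rangle\geq x,\ \langle v_2,v_3\rangle\geq y,\ \langle v_1,v_3\rangle\geq z\bigr).
\end{equation}

\begin{lemma}\label{lem:symmetries}
The functions $M$, $M_H$ and $S$ are continuous and at most $m$. The differences $M-S$ and $M-m$ are $\Gamma$-invariant.
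\end{lemma}

\begin{proof}
When one of the $f_i$ is the constant $1$, the value of $T$ is the product of the other two integrals. This gives the first three bounds in $m$, and the fourth follows from $T(1-f_1,1-f_2,1-f_3)\geq0$. Taking a convex combination of $f_i$ with $0$ or $1$ preserves any invariance, and it changes $T$ by at most the change in $\int f_i$. So $M$ and $M_H$ are continuous. So is $S$, by \eqref{eq:threepoints}.

We have
\[T(f_1,f_2,f_3)=\iiint f_1(g_1^{-1}g_2)f_2(g_2^{-1}g_3)f_3(g_1^{-1}g_3)\,dg_1\,dg_2\,dg_3.\]
Permuting the $g_i$ permutes the three functions, up to composition with inversion. Hence $M$ is symmetric, as are $S$ and $m$. Finally, each of $M,S,m$ satisfies
\[F(1-a,1-b,c)=F(a,b,c)+c(1-a-b).\]
For $M$, replace $f_1,f_2$ by $1-f_1,1-f_2$. For $S$, replace $v_2$ by $-v_2$ in \eqref{eq:threepoints}. For $m$ this is a direct check.
\end{proof}

\subsection{The second derivatives of $S$}
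For fixed $a$ and $b$, write $N(\zeta):=1-(xy-\zeta pq)^2$, so that $N(\xi_3)=r^2$.

\begin{lemma}\label{lem:model}
We have $S\geq abc$ everywhere, and $S=m$ outside $\cE$. On $\cE$ the function $S$ is smooth and
\begin{equation}\label{eq:hessianS}
S_{aa}=-\frac{\Delta}{\pi p^2},\qquad S_{bb}=-\frac{\Delta}{\pi q^2},\qquad S_{cc}=-\frac{\Delta}{\pi r^2},\qquad S_{ab}=\frac{\gamma_3}{\pi}.
\end{equation}
At points of $\cE$ with $a+b\leq1$,
\begin{equation}\label{eq:deficit}
ab-S=\frac{(pq)^3}{4\pi}\int_{\xi_3}^1\frac{(\zeta-\xi_3)\sqrt{1-\zeta^2}}{N(\zeta)}\,d\zeta.
\end{equation}
\end{lemma}

\begin{proof}
Outside $\cE$, either one of the $\theta_i$ is at least the sum of the others, or $\theta_1+\theta_2+\theta_3\geq2\pi$. In the first case, two of the events in \eqref{eq:threepoints} imply the third. In the second, the three events cannot all fail. Either way $S$ equals one of the four terms defining $m$, so $S=m$.

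Conditioning on $\langle v_1,v_3\rangle$ shows that $S_c$ is the normalised area of the intersection of two caps of radii $\theta_1$ and $\theta_2$ whose centres are at distance $\theta_3$. This area is smooth on $\cE$. By symmetry all the first derivatives of $S$ are smooth there. The derivative of the area with respect to $a$ is the proportion of the first boundary circle that lies in the second cap, namely $\gamma_2/\pi$. By symmetry $S_{ab}=\gamma_3/\pi$.

To compute $S_{cc}$, place both centres on the equator. The boundary circles meet at latitudes $\pm\eta$, where $\Delta=r\sin\eta$. Rotate one cap away from the other about the polar axis. The area of the intersection decreases at a rate equal to the flux of the rotation field through an arc joining these two points. The field has stream function $\sin(\text{latitude})$, so the flux is $2\sin\eta$. Dividing by $4\pi$ and using $dc=\frac12r\,d\theta_3$ gives the formula for $S_{cc}$. Those for $S_{aa}$ and $S_{bb}$ follow by symmetry.

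For fixed $a,b\in(0,1)$, the continuous function $c\mapsto S_c$ is therefore decreasing on the interval corresponding to $\cE$, and it is constant on either side. So $S$ is concave in $c$, whence $S\geq abc$. If $a+b\leq1$, then $S=ab$ and $S_c=0$ at $\theta_3=\theta_1+\theta_2$, which corresponds to $\xi_3=1$. Taylor's formula at this point, with $dc=\frac12pq\,d\xi_3$, gives \eqref{eq:deficit}.
\end{proof}

In particular, $M\leq S$ and $M_H\leq S$ outside $\cE$.

\subsection{A fundamental domain}
Every $\Gamma$-orbit in $\cE$ meets
\[\cW:=\{(a,b,c)\in\cE \mid x\geq|z|,\ y\geq|z|\}.\]
The elements of $\Gamma$ permute the $\xi_i$ and change an even number of their signs. Hence
\[\xi_*:=\begin{cases}\min_i|\xi_i|&\text{if }\xi_1\xi_2\xi_3>0,\\0&\text{otherwise}\end{cases}\]
is a continuous $\Gamma$-invariant function on $\cE$. We will also use
\[P:=yp,\qquad Q:=xq,\qquad R:=pq.\]
Since $P^2+R^2=p^2$ and $Q^2+R^2=q^2$, we find that
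\begin{equation}\label{eq:N}
N(\zeta)=P^2+Q^2+2\zeta PQ+(1-\zeta^2)R^2.
\end{equation}

\begin{lemma}\label{lem:domain}
On $\cW$ we have $a+b\leq1$, $m=ab$ and $P,Q\geq0$. Moreover
\[|\xi_3|=\min_i|\xi_i|,\qquad\xi_*=\max(\xi_3,0),\qquad\xi_3>-\tfrac12.\]
If $\xi_3\geq0$, then
\begin{equation}\label{eq:cone}
\xi_3^2R^2\leq(1+2\xi_3)PQ.
\end{equation}
\end{lemma}

\begin{proof}
The conditions defining $\cW$ read $\max(a,b)\leq c\leq1-\max(a,b)$, which gives the first assertions. They also give $r\geq\max(p,q)$. By the law of sines, $\gamma_3$ has the largest sine, so $|\xi_3|$ is minimal. By \eqref{eq:xi} we have $\xi_1,\xi_2\leq0$, and the formula for $\xi_*$ follows. If $\xi_3\leq0$, then $\gamma_3$ is the largest angle. It exceeds $\pi/3$ because the sum of the angles exceeds $\pi$.

By \eqref{eq:N}, the inequalities $r^2\geq p^2$ and $r^2\geq q^2$ amount to
\[\xi_3^2R^2\leq\min(P,Q)^2+2\xi_3PQ,\]
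which implies \eqref{eq:cone}.
\end{proof}

\section{Second variation along translations}\label{sec:variation}

\subsection{Preliminaries to the proof}
The following lemma is the only place where semi-simplicity is used.

\begin{lemma}\label{lem:subgroups}
No closed connected subgroup of $G$ has codimension one. If $H$ is a closed connected subgroup of codimension two with Lie algebra $\mathfrak h$, then $\Ad(H)$ acts on $\mathfrak h^\perp$ as the full group of rotations of this plane.
\end{lemma}

\begin{proof}
If $H$ has codimension $d\in\{1,2\}$, it acts on $\mathfrak h^\perp$ through a connected subgroup of $\SO_d(\mathbb{R})$. If this action were trivial, then $\mathfrak h$ would be an ideal and $\mathfrak g/\mathfrak h$ would be semi-simple of dimension $d$. This is impossible.
\end{proof}

\begin{definition*}
A \emph{test function} for $M_H$ at $(a_0,b_0,c)\in(0,1)^3$ is a $C^2$ function $\varphi(a,b)$, defined near $(a_0,b_0)$, such that $M_H(\cdot,\cdot,c)-\varphi$ has a local maximum at $(a_0,b_0)$ and such that $\varphi_{aa}<0$ and $\varphi_{bb}<0$ there.
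\end{definition*}

To avoid any question about the regularity of extremal sets, we work with smooth functions that are exactly extremal for a penalised problem. Given smooth $f_1,f_2$, define $V,W:G\to\mathfrak g$ by
\[\langle V(g),X\rangle=\frac{d}{dt}\Big|_{t=0}f_1(ge^{tX}),\qquad\langle W(h),X\rangle=\frac{d}{dt}\Big|_{t=0}f_2(e^{-tX}h).\]
By invariance of the Haar measure, $\int V=\int W=0$.

\begin{lemma}[Smooth approximate maximisers]\label{lem:maximisers}
Let $\varphi$ be a test function for $M_H$ at $(a_0,b_0,c)$. There is a sequence of smooth triples $f_1,f_2,f_3:G\to[0,1]$, with $f_1$ right $H$-invariant, $f_2$ left $H$-invariant and $\int f_3=c$, along which
\[\left(\textstyle\int f_1,\int f_2\right)\to(a_0,b_0),\qquad T(f_1,f_2,f_3)\to M_H(a_0,b_0,c).\]
For each triple there are positive continuous functions $w_1,w_2$ and a symmetric $2\times2$ matrix $K$, with $K\to\nabla^2\varphi(a_0,b_0)$ along the sequence, such that
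\begin{equation}\label{eq:jacobi}
w_1(g)V(g)=\int f_3(gh)W(h)\,dh,\qquad w_2(h)W(h)=\int f_3(gh)V(g)\,dg,
\end{equation}
and such that
\begin{equation}\label{eq:second}
2T(\phi_1,\phi_2,f_3)-\int w_1\phi_1^2-\int w_2\phi_2^2\leq\sum_{i,j}K_{ij}\int\phi_i\int\phi_j
\end{equation}
for all continuous $\phi_1,\phi_2$ that are respectively right and left $H$-invariant.
\end{lemma}

\begin{proof}
Add $((a-a_0)^2+(b-b_0)^2)^2$ to $\varphi$. This does not change its Hessian at $(a_0,b_0)$, and it makes that point the unique maximum of $M_H(\cdot,\cdot,c)-\varphi$ on a small closed disc $U\subset(0,1)^2$ centred there. Let $\epsilon>0$. By mollifying, choose a smooth $f_3:G\to[0,1]$ of integral $c$ for which some admissible pair with integrals $(a_0,b_0)$ has $T\geq M_H(a_0,b_0,c)-\epsilon$.

Put $\cH(t):=t\log t+(1-t)\log(1-t)$, and maximise
\[J(f_1,f_2):=T(f_1,f_2,f_3)-\epsilon\int\cH(f_1)-\epsilon\int\cH(f_2)-\varphi\left(\textstyle\int f_1,\int f_2\right)\]
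over the $[0,1]$-valued pairs that have the required invariance and whose integrals lie in $U$. These pairs form a weakly compact subset of $L^2\times L^2$. The first term is weakly continuous on it because the kernel $f_3(gh)$ defines a compact operator, and $\cH$ is convex. So a maximiser exists. Since $|\cH|\leq1$ and the maximum on $U$ is strict, the two stated limits hold as $\epsilon\to0$. In particular, the integrals lie in the interior of $U$ for small $\epsilon$.

The function $\Psi(g):=\int f_2(h)f_3(gh)\,dh$ is smooth and right $H$-invariant. Choose $\tau\in\mathbb{R}$ so that $(1+e^{(\tau-\Psi)/\epsilon})^{-1}$ has the same integral as $f_1$. At each $g$, the value of this function is the unique maximiser of $t\mapsto t(\Psi(g)-\tau)-\epsilon\cH(t)$. It must therefore equal $f_1$ almost everywhere. Thus $f_1$ is smooth, takes values in $(0,1)$ and satisfies $\epsilon\cH'(f_1)=\Psi-\tau$. Differentiate this equation using
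\[\Psi(ge^{tX})=\int f_2(e^{-tX}h)f_3(gh)\,dh.\]
We obtain the first identity in \eqref{eq:jacobi}, with $w_1:=\epsilon\cH''(f_1)$. The same argument applies to $f_2$, with $w_2:=\epsilon\cH''(f_2)$.

Finally, $(f_1+t\phi_1,f_2+t\phi_2)$ is admissible for small $|t|$. The second derivative of $J$ along this line is non-positive. This is \eqref{eq:second}, with $K$ the Hessian of $\varphi$ at $(\int f_1,\int f_2)$.
\end{proof}

Discarding finitely many terms, we may assume that $K_{11},K_{22}<0$. By \eqref{eq:jacobi}, the values of $V$ and those of $W$ span the same subspace $\cV\subset\mathfrak g$. Its orthogonal complement is the Lie algebra of the group of right translations fixing $f_1$. It is also that of the group of left translations fixing $f_2$.

Suppose that $\cV\neq0$. Let $(\cdot,\cdot)$ be any scalar product on $\cV$, with norm $|\cdot|$, and put $m_1:=\int|V|$ and $m_2:=\int|W|$. Give $G\times G$ the probability measure with density $|V(g)||W(h)|/(m_1m_2)$, and consider the random variable
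\[Z:=\frac{(V(g),W(h))}{|V(g)||W(h)|}.\]
It has mean zero because $\int V=0$.

\begin{lemma}\label{lem:angle}
Suppose that $|V|$ is right $H$-invariant and $|W|$ is left $H$-invariant. Then, for every $\rho\in[-1,1]$,
\[\sqrt{K_{11}K_{22}}-\rho K_{12}\leq\mathbb{E}\max(Z-\rho,0).\]
\end{lemma}

\begin{proof}
Write $k:=f_3(gh)$, $t:=\mathbb{E}k$ and $u:=\mathbb{E}(kZ)$. By \eqref{eq:jacobi},
\[\int w_1|V|^2=\int w_2|W|^2=m_1m_2u,\]
while $T(|V|,|W|,f_3)=m_1m_2t$. Apply \eqref{eq:second} to arbitrary multiples of $|V|/m_1$ and $|W|/m_2$. With $\sigma:=m_2/m_1$, it says that
\[\begin{pmatrix}u\sigma-|K_{11}|&K_{12}-t\\K_{12}-t&u/\sigma-|K_{22}|\end{pmatrix}\]
is positive semidefinite. Therefore $u\geq\sqrt{K_{11}K_{22}}$ and, by the AM--GM inequality,
\[(K_{12}-t)^2\leq(u\sigma-|K_{11}|)(u/\sigma-|K_{22}|)\leq\left(u-\sqrt{K_{11}K_{22}}\right)^2.\]
So $\sqrt{K_{11}K_{22}}+|K_{12}-t|\leq u$. As $|\rho|\leq1$, we get
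\[\sqrt{K_{11}K_{22}}-\rho K_{12}\leq u-\rho t=\mathbb{E}\bigl(k(Z-\rho)\bigr).\]
We conclude using $0\leq k\leq1$.
\end{proof}

\subsection{Pairs with a circle of symmetries}

\begin{proposition}\label{prop:invariant}
If $H$ is a closed connected subgroup of codimension two, then $M_H\leq S$ on $[0,1]^3$.
\end{proposition}

\begin{proof}
Suppose that $M_H>S$ at some point, and fix its third coordinate $c$. For small $\eta>0$, put
\[\varphi(a,b):=S(a,b,c)+\eta\bigl(a(1-a)+b(1-b)\bigr).\]
Then $M_H(\cdot,\cdot,c)-\varphi$ has a positive maximum over $[0,1]^2$, say at $(a_0,b_0)$. There $M_H>S$, so $(a_0,b_0,c)\in\cE$, and $\varphi$ is a test function by \eqref{eq:hessianS}. Apply Lemma \ref{lem:maximisers}. Since $M_H>S\geq a_0b_0c$ at our point, $f_1$ is eventually non-constant, and so $\cV\neq0$.

Both $V$ and $W$ take values in the plane $\mathfrak h^\perp$. For $h_0\in H$ we have $V(gh_0)=\Ad(h_0^{-1})V(g)$ and $W(h_0h)=\Ad(h_0)W(h)$. Take the invariant scalar product in Lemma \ref{lem:angle}, so that $|V|$ and $|W|$ have the required invariance. By Lemma \ref{lem:subgroups}, the direction of $V$ is uniformly distributed in the plane, and it is independent of $W$. Hence $Z$ is distributed as the cosine of a uniform angle. Taking $\rho=\cos\gamma_3$ and passing to the limit, we find that
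\[\sqrt{\varphi_{aa}\varphi_{bb}}-\varphi_{ab}\cos\gamma_3\leq\frac{\sin\gamma_3-\gamma_3\cos\gamma_3}{\pi}\]
at $(a_0,b_0)$. But $\varphi_{ab}=\gamma_3/\pi$ and $\sqrt{\varphi_{aa}\varphi_{bb}}>\sqrt{S_{aa}S_{bb}}=\sin\gamma_3/\pi$, a contradiction.
\end{proof}

\subsection{Pairs without such a symmetry}

\begin{proposition}[The differential inequality]\label{prop:differential}
Let $\varphi$ be a test function for $M$ at a point where $M>S$. Then, at that point and for every $\xi\in[-1,1]$,
\begin{equation}\label{eq:pde}
\pi\sqrt{\varphi_{aa}\varphi_{bb}}+\frac{\pi\xi}{3}\left(\varphi_{ab}-\frac12\right)\leq\frac\pi6\sqrt{3+\xi^2}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:maximisers} with $H$ trivial. By continuity of $S$, we eventually have $T(f_1,f_2,f_3)>S(\int f_1,\int f_2,c)$. Let $d:=\dim\cV$. If $d=0$, then $f_1$ is constant, which contradicts $S\geq abc$. Lemma \ref{lem:subgroups} excludes $d=1$. If $d=2$, then $f_1$ and $f_2$ are respectively right and left invariant under the same closed connected subgroup of codimension two, which contradicts Proposition \ref{prop:invariant}. So $d\geq3$.

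Start from any norm on $\cV$ given by a scalar product, and minimise $\int|LV|$ over $L\in\operatorname{SL}(\cV)$. Since $V$ is continuous and spans $\cV$, this integral is bounded below by a positive multiple of $\lVert L\rVert$. The minimum is therefore attained. Use the norm $v\mapsto|Lv|$ given by a minimiser. In this norm the first-order condition reads
\[\int_{\{V\neq0\}}\frac{(V,v)^2}{|V|}=\frac{m_1}{d}|v|^2\qquad(v\in\cV).\]
It follows that $\mathbb{E}Z^2=1/d\leq\frac13$. Since $\mathbb{E}Z=0$,
\[\mathbb{E}\max(Z-\rho,0)=\frac{\mathbb{E}|Z-\rho|-\rho}{2}\leq\frac{\sqrt{\frac13+\rho^2}-\rho}{2}.\]
Apply Lemma \ref{lem:angle} with $\rho=-\xi/3$ and pass to the limit.
\end{proof}

\section{A barrier for obtuse triangles}\label{sec:barrier}

We want a function that lies above $S$, equals $S$ at non-obtuse triangles and violates \eqref{eq:pde}. As the triangle becomes very obtuse, $S$ itself ceases to violate \eqref{eq:pde}. We therefore add a correction that makes it less concave near right angles, where there is room to spare, and more concave further on. We stop once the corrected function has passed the trivial bound $m$.

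\subsection{The correction}
Let $\chi$ be the even function on $(-1,1)$ defined by
\[\chi''(\xi)=\sqrt{1-\xi^2}-\tfrac9{10},\qquad\chi(0)=\chi'(0)=0.\]
Explicitly,
\begin{equation}\label{eq:chi}
\chi(\xi)=\tfrac12\xi\arcsin\xi+\tfrac16(2+\xi^2)\sqrt{1-\xi^2}-\tfrac13-\tfrac9{20}\xi^2.
\end{equation}
For $0\leq\xi\leq\frac34$, write $w:=\xi^2$, $s:=\sqrt{1-w}$ and $\lambda:=\arcsin\xi$. Define
\begin{align*}
\alpha_1&:=\xi s+\lambda-0.9\xi,&\alpha_2&:=s^3+s+\xi\lambda-1-0.45w,\\
\beta_1&:=4(s+\xi\lambda)-3.9-0.45w,&\beta_2&:=s^2\lambda+\chi'(\xi).
\end{align*}
Finally, put $\ell:=0.9165+0.128w$ and
\begin{align*}
\Lambda_0&:=\sqrt{0.9(1-0.45w)}+0.3w-\ell,\\
\Lambda_1&:=2\alpha_1+\tfrac13\xi\beta_1-2\xi\ell,\\
\Lambda_2&:=\alpha_2+\tfrac13\xi\beta_2-(1-w)\ell.
\end{align*}
The following facts are verified in Appendix \ref{sec:appendix}.

\begin{lemma}\label{lem:numerics}
For $0\leq\xi\leq\frac34$ the following hold.
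\begin{enumerate}
\item The function $\chi(\xi)(1-\xi^2)^{-5/2}$ is non-negative and non-decreasing. The function $\chi$ is non-decreasing on $[0,\frac7{10}]$, and $\chi(\frac7{10})<0.014<\chi(\frac34)$.
\item We have $\alpha_1\geq0$, $\alpha_2>0$ and $\ell>\frac\pi6\sqrt{3+w}$.
\item We have $\Lambda_0\geq0$, $\Lambda_1\geq0$ and $\xi^2\Lambda_1+(1+2\xi)\Lambda_2\geq0$.
\end{enumerate}
\end{lemma}

On $\Omega:=\{(a,b,c)\in\cE \mid \xi_*\leq\frac34\}$ define
\[E:=\frac{\Delta^5}{4\pi(pqr)^2}\cdot\frac{\chi(\xi_*)}{(1-\xi_*^2)^{5/2}}.\]
This function is continuous, non-negative and $\Gamma$-invariant. We compare it with the smooth function
\[\widetilde E:=\frac{(pq)^3}{4\pi r^2}\chi(\xi_3).\]
Recall that $\xi_*\leq|\xi_3|$ and $\Delta=pq\sqrt{1-\xi_3^2}$. By Lemmas \ref{lem:numerics}(1) and \ref{lem:domain},
\begin{equation}\label{eq:envelope}
E\leq\widetilde E\ \text{ where }|\xi_3|\leq\tfrac34,\qquad E=\widetilde E\ \text{ on }\cW\cap\{0\leq\xi_3\leq\tfrac34\}.
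\end{equation}

\subsection{Comparison with the trivial bound}

\begin{lemma}\label{lem:cutoff}
On $\cW$ we have $S+E>m$ when $\xi_3=\frac34$, and $S+E<m$ when $\xi_3\leq\frac7{10}$.
\end{lemma}

\begin{proof}
Write $\xi:=\xi_3$ and recall that $m=ab$. If $\xi\leq0$, then $E=0$ and $S<ab$ by \eqref{eq:deficit}. For $\xi\geq0$, by \eqref{eq:deficit} and \eqref{eq:envelope}, we must compare $\chi(\xi)$ with
\[I:=\int_\xi^1\frac{N(\xi)}{N(\zeta)}(\zeta-\xi)\sqrt{1-\zeta^2}\,d\zeta.\]

Suppose that $\xi=\frac34$. By \eqref{eq:cone} we have $R^2\leq\frac{40}9PQ$. So $(P^2+Q^2,PQ,R^2)$ is a non-negative combination of
\[(1,0,0),\qquad(2,1,0),\qquad(2,1,\tfrac{40}9).\]
The expression \eqref{eq:N} is linear in this vector. For the first two generators it is non-decreasing in $\zeta$. For the third it equals $\frac19(1+\zeta)(58-40\zeta)$, which decreases on $[\frac34,1]$ from the value $\frac{49}9$. Hence
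\[\frac{N(3/4)}{N(\zeta)}\leq\frac{49}{(1+\zeta)(58-40\zeta)}\qquad(\tfrac34\leq\zeta\leq1).\]
The function $49(1+\zeta)^{-1/2}(58-40\zeta)^{-1}$ is log-convex, so it lies below its chord. Its values at the endpoints are $\sqrt7/2$ and $49/(18\sqrt2)$. The weight $(\zeta-\frac34)\sqrt{1-\zeta}$ has mass $\frac1{120}$ on $[\frac34,1]$, and its barycentre lies $\frac47$ of the way along the interval. Therefore
\[I\leq\frac1{120}\left(\frac37\cdot\frac{\sqrt7}2+\frac47\cdot\frac{49}{18\sqrt2}\right)<0.0139<\chi(\tfrac34).\]

Suppose now that $0\leq\xi\leq\frac7{10}$. By \eqref{eq:N} we have $N(\xi)\geq2(1+\xi)PQ$ and, for $\xi\leq\zeta\leq1$,
\[N(\zeta)\leq N(\xi)+2(1-\xi)PQ\leq\frac{2}{1+\xi}N(\xi).\]
Using also $\sqrt{1-\zeta^2}\geq\sqrt{1+\xi}\sqrt{1-\zeta}$, we obtain
\[I\geq\tfrac2{15}(1+\xi)^{3/2}(1-\xi)^{5/2}.\]
The right-hand side decreases with $\xi$ and exceeds $0.0145$ at $\xi=\frac7{10}$. So $I>\chi(\xi)$ by Lemma \ref{lem:numerics}(1).
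\end{proof}

\subsection{The Hessian of the barrier}

\begin{lemma}\label{lem:strict}
Consider a point of $\cW$ with $\xi:=\xi_3\leq\frac34$. Let $\varphi:=S(\cdot,\cdot,c)$ if $\xi<0$, and $\varphi:=(S+\widetilde E)(\cdot,\cdot,c)$ if $\xi\geq0$. Then $\varphi_{aa},\varphi_{bb}<0$ at this point, and \eqref{eq:pde} fails there for this value of $\xi$.
\end{lemma}

\begin{proof}
Write $w=\xi^2$, $s=\sqrt{1-w}$ and $\lambda=\arcsin\xi$. By \eqref{eq:hessianS},
\begin{equation}\label{eq:hessianS2}
\pi S_{aa}=-\frac qps,\qquad\pi S_{bb}=-\frac pqs,\qquad\pi\left(S_{ab}-\tfrac12\right)=\lambda.
\end{equation}
If $\xi<0$, then $w<\frac14$ by Lemma \ref{lem:domain}. The left-hand side of \eqref{eq:pde} is
\[s+\tfrac13\xi\lambda\geq\sqrt{1-w}+\tfrac13w\geq\tfrac{\sqrt3}2+\tfrac1{12}>0.949,\]
whereas the right-hand side is at most $\frac\pi6\sqrt{13/4}<0.944$.

\smallbreak
Suppose that $\xi\geq0$, and put $Y:=(pq)^3\chi(\xi_3)$. As $r$ does not depend on $a$ or $b$, the Hessian of $\pi r^2\widetilde E$ in $(a,b)$ is the Hessian of $Y$ in $(x,y)$. From
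\[(\xi_3)_x=\frac{P+\xi Q}{p^2q},\qquad(\xi_3)_y=\frac{Q+\xi P}{pq^2}\]
we get $Y_x=pq^2\bigl(-3Q\chi+(P+\xi Q)\chi'\bigr)$. A second differentiation gives
\begin{align*}
\frac pqY_{xx}&=\chi''P^2+2(\xi\chi''-2\chi')PQ+(3\chi-3\xi\chi'+w\chi'')Q^2+(\xi\chi'-3\chi)R^2,\\
Y_{xy}&=(\xi\chi''-2\chi')(P^2+Q^2)+\bigl(9\chi-5\xi\chi'+(1+w)\chi''\bigr)PQ+\chi'R^2.
\end{align*}
The formula for $\frac qpY_{yy}$ is obtained by exchanging $P$ and $Q$. By \eqref{eq:chi}, we have $\chi'=\frac12(\xi s+\lambda)-0.9\xi$ and
\begin{align*}
\xi\chi''-2\chi'&=0.9\xi-\lambda,\\
3\chi-3\xi\chi'+w\chi''&=s-1+0.45w,\\
\xi\chi'-3\chi&=1-s-\xi\lambda+0.45w,\\
9\chi-5\xi\chi'+(1+w)\chi''&=4s+2\xi\lambda-3.9-0.45w.
\end{align*}
Combining these with \eqref{eq:hessianS2} and $r^2=P^2+Q^2+2\xi PQ+s^2R^2$, we obtain
\begin{align*}
-\pi r^2\tfrac pq\varphi_{aa}&=0.9P^2+(1-0.45w)Q^2+2\alpha_1PQ+\alpha_2R^2,\\
-\pi r^2\tfrac qp\varphi_{bb}&=(1-0.45w)P^2+0.9Q^2+2\alpha_1PQ+\alpha_2R^2,\\
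\pi r^2\left(\varphi_{ab}-\tfrac12\right)&=0.9\xi(P^2+Q^2)+\beta_1PQ+\beta_2R^2.
\end{align*}
In the first two lines every term is non-negative and the last is positive. So $\varphi_{aa},\varphi_{bb}<0$, and the Cauchy--Schwarz inequality gives
\[\pi r^2\sqrt{\varphi_{aa}\varphi_{bb}}\geq\sqrt{0.9(1-0.45w)}\,(P^2+Q^2)+2\alpha_1PQ+\alpha_2R^2.\]
Consequently,
\[r^2\left(\pi\sqrt{\varphi_{aa}\varphi_{bb}}+\frac{\pi\xi}3\left(\varphi_{ab}-\frac12\right)-\ell\right)\geq\Lambda_0(P^2+Q^2)+\Lambda_1PQ+\Lambda_2R^2.\]
We claim that the right-hand side is non-negative. If $\Lambda_2\geq0$, this follows from $\Lambda_0,\Lambda_1\geq0$. If $\Lambda_2<0$, then $\xi>0$ by Lemma \ref{lem:numerics}(3), and \eqref{eq:cone} gives
\[\Lambda_1PQ+\Lambda_2R^2\geq\xi^{-2}\bigl(\xi^2\Lambda_1+(1+2\xi)\Lambda_2\bigr)PQ\geq0.\]
Since $\ell>\frac\pi6\sqrt{3+w}$, inequality \eqref{eq:pde} fails.
\end{proof}

\section{Counting solutions in sets of arbitrary measure}\label{sec:proofs}

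\subsection{The maximum principle}

\begin{proposition}\label{prop:comparison}
We have $M\leq S+E$ on $\Omega$.
\end{proposition}

\begin{proof}
Suppose that $M-S-E$ takes a positive value $\delta$ on $\Omega$. The set $\{M-S\geq\delta\}$ is compact, and it is contained in $\cE$ because $M\leq S$ elsewhere. Since $E\geq0$ and $\Omega$ is closed in $\cE$, the function $M-S-E$ attains a positive maximum on $\Omega$. By $\Gamma$-invariance, we may take the maximum point in $\cW$. Note that $M>S$ there.

At this point $\xi_3\leq\frac34$. Equality is impossible, since Lemma \ref{lem:cutoff} would give $S+E>m\geq M$. So $|\xi_3|<\frac34$, and the point is interior to $\Omega$. Let $\varphi$ be as in Lemma \ref{lem:strict}. If $\xi_3<0$, then all the $\xi_i$ are negative and $E$ vanishes nearby. If $\xi_3\geq0$, then \eqref{eq:envelope} gives $E\leq\widetilde E$ nearby, with equality at the point. In both cases $M(\cdot,\cdot,c)-\varphi$ has a local maximum at our point, so $\varphi$ is a test function for $M$. Proposition \ref{prop:differential} and Lemma \ref{lem:strict} now contradict each other.
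\end{proof}

\subsection{The Riesz--Sobolev inequality}

\begin{proof}[Proof of Theorem \ref{thm:RS}]
Outside $\cE$ we know that $M\leq S$. On $\cE$, the inequalities \eqref{eq:acute} read $x\geq yz$, $y\geq zx$ and $z\geq xy$, that is, $\xi_1,\xi_2,\xi_3\leq0$. Whenever $\xi_1\xi_2\xi_3\leq0$ we have $\xi_*=0$ and $E=0$. So $M\leq S$ by Proposition \ref{prop:comparison}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diagonal}]
The triple $(a,a,a)$ satisfies \eqref{eq:acute} when $a\leq\frac12$, so it remains to compute $S(a,a,a)$. For $0<a\leq\frac12$ the triangle is equilateral, and its angle $\gamma$ satisfies
\[\cos\gamma=\frac{x}{1+x},\qquad\sin\gamma=\frac{\sqrt{1+2x}}{1+x}.\]
By \eqref{eq:hessianS} and symmetry,
\[\frac{d^2}{da^2}S(a,a,a)=\frac{6\gamma-3\sin\gamma}{\pi}.\]
The expression in the theorem has first derivative $\frac3{2\pi}(\pi-(1+2x)\gamma)$ with respect to $a$, and its second derivative is the one just displayed. It vanishes at $a=0$ together with its first derivative. So does $S(a,a,a)$, which lies between $0$ and $a^2$. The two functions therefore agree.
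\end{proof}

\subsection{Product sets}

\begin{proof}[Proof of Theorem \ref{thm:product}]
Let $c$ be the claimed lower bound. Then $z=xy-\frac7{10}pq$, so $(a,b,c)\in\cE$ and $\xi_3=\frac7{10}$. Move this point into $\cW$ by an element of $\Gamma$. By Lemma \ref{lem:domain}, the new point has $|\xi_3|\leq\frac7{10}$. Proposition \ref{prop:comparison} and Lemma \ref{lem:cutoff} give $M\leq S+E<m$ there. Since $M-m$ is $\Gamma$-invariant, we have $M(a,b,c)<ab$ at the original point.

If $\mu(AB)\leq c$, there is a function $f_3:G\to[0,1]$ of integral $c$ that equals $1$ on $AB$. Then $T(1_A,1_B,f_3)=ab$, a contradiction.
\end{proof}

\section{Closing remarks}\label{sec:closing}

\subsection{Very obtuse triangles}
Conjectures \ref{conj:BG} and \ref{conj:RS} remain open, and so does the analogue of Theorem \ref{thm:diagonal} for $\frac12<a<\frac34$. For $a\geq\frac34$ the trivial bound is attained by tubes.

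A better barrier could enlarge the range of Theorem \ref{thm:RS}, but Lemma \ref{lem:angle} alone does not give the conjecture. Suppose that $V$ and $W$ are uniformly distributed on the vertices of the same regular tetrahedron. Then $\mathbb{E}\max(Z-\rho,0)=(1-\rho)/4$ for $\rho$ near $1$, whereas the corresponding quantity for tubes has order $(1-\rho)^{3/2}$. To reach nearly degenerate triangles in this way, one would have to show that the normals of an extremal triple cannot concentrate near a few directions.

\subsection{Cases of equality}
Our argument finds the maximum but does not identify all the maximisers. The translations $(A,B,C)\mapsto(g_1Ag_2^{-1},g_2Bg_3^{-1},g_1Cg_3^{-1})$ preserve $T$.

\begin{problem}
Suppose that the inequalities \eqref{eq:acute} are strict. Is every triple in $\SO_3(\mathbb{R})$ that attains equality in Theorem \ref{thm:RS} a translate of $(D_a,D_b,D_c)$, up to null sets?
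\end{problem}

\appendix
\section{Estimates in one variable}\label{sec:appendix}

We prove Lemma \ref{lem:numerics}. Throughout, $0\leq\xi\leq\frac34$, so that $0\leq w\leq\frac9{16}$ and $s>0.66$.

\smallbreak
\emph{Part (1).} We have
\[1-\frac w2-s=\frac{w^2}{2(1+s)^2}\leq\frac{w^2}5.\]
Integrating $\chi''=s-0.9$ therefore gives
\begin{equation}\label{eq:chibounds}
\chi'\geq\xi\left(0.1-\frac w6-\frac{w^2}{25}\right)\geq\xi(0.1-0.19w),
\end{equation}
and then $\chi\geq0.05w-0.0475w^2\geq0.023w$. It follows that
\[(1-w)\chi'+5\xi\chi\geq\xi(0.1-0.175w+0.19w^2)\geq0.\]
This is the monotonicity of $\chi(\xi)(1-\xi^2)^{-5/2}$. By \eqref{eq:chibounds} we also have $\chi'\geq0$ for $w\leq0.49$. Finally, \eqref{eq:chi} gives $\chi(\frac7{10})=0.01392\ldots$ and $\chi(\frac34)=0.01405\ldots$.

\smallbreak
\emph{Part (2).} The derivative of $s+\xi\lambda$ with respect to $\xi$ is $\lambda$. Discarding non-negative terms from the Taylor series gives
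\[\lambda\geq\xi\left(1+\frac w6\right),\qquad s+\xi\lambda\geq1+\frac w2+\frac{w^2}{24}+\frac{w^3}{80},\qquad s^3\geq1-\frac{3w}2+\frac{3w^2}8+\frac{w^3}{16}.\]
Together with \eqref{eq:chibounds} and $\alpha_1=2\chi'+0.9\xi$, these yield
\begin{equation}\label{eq:coefficients}
\begin{aligned}
\alpha_1&\geq\xi(1.1-0.38w),&\qquad\alpha_2&\geq1-1.45w+\tfrac5{12}w^2+\tfrac3{40}w^3,\\
\beta_1&\geq0.1+1.55w,&\qquad\beta_2&\geq\xi\left(1.1-1.024w-\tfrac16w^2\right).
\end{aligned}
\end{equation}
In particular, $\alpha_1\geq0$ and $\alpha_2>0$. The derivative of $\frac\pi6\sqrt{3+w}$ with respect to $w$ is at least $0.138$ on our interval, while that of $\ell$ is $0.128$. It thus suffices to compare the two functions at $w=\frac9{16}$, where $\ell=0.9885$ and $\frac\pi6\sqrt{3+w}=0.98827\ldots$.

\smallbreak
\emph{Part (3).} The function $\Lambda_0$ is concave in $w$. It is positive at $w=0$, since $\sqrt{0.9}>0.9165$. It is positive at $w=\frac9{16}$, since $0.6721875>0.81975^2$. Hence $\Lambda_0\geq0$. By \eqref{eq:coefficients},
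\[\Lambda_1\geq\xi(0.4-0.5w)\geq0,\qquad\Lambda_2\geq0.0835-0.295w+0.203w^2+0.019w^3.\]
The last polynomial is decreasing on $[0,\frac9{16}]$. It is positive at $w=0.36$ and exceeds $-0.015$ at $w=\frac9{16}$. So $\Lambda_2\geq0$ for $\xi\leq0.6$, which settles this range. For $0.6\leq\xi\leq0.75$ we have
\[\Lambda_1+\frac{1+2\xi}{\xi^2}\Lambda_2\geq0.4\xi-0.5\xi^3-0.015\left(\frac1{\xi^2}+\frac2\xi\right).\]
The right-hand side is concave in $\xi$. It exceeds $0.04$ at $\xi=0.6$ and $0.02$ at $\xi=0.75$, so it is positive throughout. This completes the proof.

\end{document}
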